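\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Rat}{{\rm Rat}}
\newcommand{\PSL}{{\rm PSL}(2,\mathbb{C})}
\newcommand{\ex}{{\rm ex}}
\newcommand{\ol}{\overline}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}\par\smallskip}

\begin{document}

\title[Global topology of hyperbolic components]{Global topology of hyperbolic components:\\ affine varieties or infinite homology}
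\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which hyperbolic components of the moduli space $M_d$ of rational maps have finite topological type. The answer depends on one integer, the excess, which counts the critical points beyond the first two in each attracting basin with infinitely connected components. A component of excess zero is homeomorphic to a complex affine variety, namely a finite quotient of a finite cover of an explicit model variety. A component of excess $s>0$ has infinite $k$-th Betti number for every $1\le k\le s$. The proof uses quasiconformal surgery, Hurwitz varieties, and a formula for the winding numbers of multipliers.
\end{abstract}

\subjclass[2020]{Primary 37F46; Secondary 37F10, 37F15}
\keywords{hyperbolic component, moduli space, global topology, Betti number}
\maketitle

\section{Introduction and main theorem}

This paper studies the topology of hyperbolic components of rational maps, in every degree and with no restriction on the Julia set. We first fix notation.

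For $d\geq2$, write $\Rat_d$ for the space of degree $d$ rational maps of $\Ch$, and $M_d=\Rat_d/\PSL$ for the space of their conjugacy classes. A map is \emph{hyperbolic} if each critical orbit converges to an attracting cycle. Such maps form an open subset of $M_d$, whose connected components are the \emph{hyperbolic components}. Wang and Yin \cite[Question 1.1]{WY} asked for the global topology of these components. They are transcendental objects, so the first thing to decide is whether a finite description can exist.

\begin{que}
Which hyperbolic components have finite topological type, and what are they?
\end{que}

Several cases are known. When the Julia set is connected, the component is a finite quotient of $\mathbb R^{4d-4}$, by Milnor \cite{M2}. Degree two was treated by Rees \cite{R}; see also \cite{GK,M1}. When the Julia set is a Cantor set of circles, Wang and Yin \cite{WY} showed that the component is a finite quotient of $\mathbb R^{4d-4-n}\times\mathbb T^n$, and Qiu and Yang \cite{QY} counted these components. Luo \cite{L} gave dynamical models for maps whose Fatou components are all finitely connected. In the other direction, McMullen \cite{Mc1} found maps whose modular group is not finitely generated, and the shift locus of cubic polynomials is known to have infinite type \cite{BH,Ca}.

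To state the general answer, let $B$ be the \emph{basin} of an attracting cycle, that is, the set of all points attracted to it. Let $n(B)$ be the number of critical points in $B$, counted with multiplicity. We call $B$ \emph{perforated} if it has an infinitely connected component. A perforated basin has $n(B)\geq2$ (Lemma \ref{cycle}). The \emph{excess} of a hyperbolic component $\cH$ is
$$\ex(\cH)=\sum_{B\ \rm perforated}\big(n(B)-2\big),$$
computed for any map in $\cH$.

\begin{thm}\label{main}
Let $\cH\subset M_d$ be a hyperbolic component, $d\geq2$.
\begin{enumerate}
\item If $\ex(\cH)=0$, then $\cH$ is homeomorphic to a complex affine algebraic variety.
\item If $\ex(\cH)>0$, then $\dim H_k(\cH;\mathbb Q)=\infty$ for every $1\leq k\leq\ex(\cH)$.
\end{enumerate}
Consequently the following are equivalent: $\cH$ is homeomorphic to an affine variety; $\cH$ has the homotopy type of a finite complex; $\pi_1(\cH)$ is finitely generated; the first Betti number of $\cH$ is finite; every perforated basin contains exactly two critical points.
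\end{thm}

Part (1) covers all maps with finitely connected Fatou components. It also covers Przytycki's exotic cubic map \cite{P}, which has a completely invariant perforated basin containing only two critical points. Part (2) applies, for $d\geq3$, to every component containing a polynomial with disconnected Julia set. If all critical points lie in one Fatou component, the excess is $2d-4$.

The proof has two independent steps.

\medskip
The \textbf{first step} identifies the variety in part (1). A map of excess zero has a finite combinatorial invariant $\sigma$, its mapping scheme. From $\sigma$ we construct
\begin{itemize}
\item a smooth affine variety $\bM_\sigma$ of dimension $2d-2$, the product of a tower of genus zero Hurwitz varieties with one copy of the surface
$$\Sigma=\{(\lambda,t,y)\in\C\times\C^*\times\C;\ y^2=t(\lambda^2-t)\}$$
for each perforated basin;
\item a space $\cF_\sigma$ of marked hyperbolic maps, and a map $\rho:\cF_\sigma\to\bM_\sigma$;
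\item a finite group $G_\sigma$ acting on both spaces, so that $\cF_\sigma/G_\sigma$ is the set $\cH_\sigma\subset M_d$ of all hyperbolic maps with scheme $\sigma$.
\end{itemize}

\begin{thm}\label{cover}
The map $\rho$ is a $G_\sigma$-equivariant finite covering of a union of components of $\bM_\sigma$. In particular, only finitely many hyperbolic components have scheme $\sigma$.
\end{thm}

The results of Milnor and of Wang and Yin quoted above are the cases $\bM_\sigma=\C^{2d-2}$ and $\bM_\sigma=\C^{2d-2-n}\times(\C^*)^n$; see Corollary \ref{explicit}.

\medskip
The \textbf{second step} detects homology by multipliers. Let $\Lambda_n(f)$ be the product of the multipliers of the repelling cycles of $f$ whose period divides $n$. This defines a continuous function $\Lambda_n:\cH\to\C^*$. Write $P_f$ for the closure of the union of the forward orbits of the critical values.

\begin{thm}\label{wind}
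Let $f$ be hyperbolic and let $D$ be a Jordan domain. Let $A\subset\ol D$ be a closed annulus in the Fatou set, having $\partial D$ as a boundary curve, with $f^n(A)\cap A=\emptyset$ for all $n\geq1$. Suppose that $\ol D\cap f(P_f)=\emptyset$, that $\ol D$ contains exactly one critical value $v$, that $v\in{\rm int}\,A$, and that $f^{-1}(v)$ contains just one critical point $c$, which is simple. Let $D'$ be the component of $f^{-1}(D)$ containing $c$.

Then dragging $v$ once around $A$, in the direction of $\partial D$, produces a closed loop of hyperbolic maps. Along this loop $\Lambda_n$ has winding number
$$\tfrac12\,\#\{x\in J(f)\cap D';\ f^n(x)=x\}.$$
\end{thm}

We show that $\ex(\cH)$ critical values can be put in this position simultaneously, in disks free of cycles of low period. This gives infinitely many independent tori.

The plan of comparing marked maps with models through a covering comes from \cite{M2,WY}. Maps between punctured spheres also appear as models in \cite{L}. Our compactness estimate adapts that of Douady and Hubbard \cite{DH}; compare \cite{CT,ZJ}. Dragging critical values is a technique of \cite{GK,BDK,P}. Theorem \ref{main} has a counterpart for Kleinian groups in McCullough's criterion for finite generation of twist groups \cite{McC}. We do not compute the degree of $\rho$, nor the Betti numbers above the excess.

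Sections \ref{dyn}--\ref{mod} set up the models. Theorem \ref{cover} and part (1) of Theorem \ref{main} are proved in Sections \ref{loc}--\ref{zero}. Theorem \ref{wind} and part (2) are proved in Sections \ref{mult} and \ref{pos}, which depend only on Section \ref{dyn}.

\section{Dynamics}\label{dyn}

We use the following standard facts about a hyperbolic map $f$; see \cite{Mc2,M3}. The Julia set has area zero. The set $P_f$ is finite outside any neighborhood of the attracting cycles. If a closed Jordan disk misses $P_f$, the diameters of the components of its $n$-th preimage tend to zero. Under perturbation, the Julia set moves by a quasiconformal isotopy of $\Ch$ that conjugates the dynamics on it \cite{MSS,S}. Hence the periods, connectivities, degrees and numbers of critical points attached to Fatou components are locally constant.

\subsection{Basins}
A periodic Fatou component is simply connected or infinitely connected \cite[\S8]{M3}. By the Riemann--Hurwitz formula, a basin is perforated exactly when its periodic components are not simply connected.

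Let $B$ have period $p$. A \emph{cycle of disks} in $B$ consists of Jordan domains $\Delta_j$, $j\in\mathbb Z/p$, one compactly contained in each periodic component, with no critical value on $\partial\Delta_j$ and with $f(\ol\Delta_j)\subset\Delta_{j+1}$. Let $\Delta_j'$ be the component of $f^{-1}(\Delta_{j+1})$ containing $\Delta_j$.

\begin{lem}\label{cycle}
The basin $B$ is perforated if and only if it has a cycle of disks for which some $\Delta_j'$ is multiply connected. Such a $\Delta'_j$ contains two critical points with distinct images.
\end{lem}

\begin{proof}
Let $B$ be perforated. Start with small disks whose boundaries avoid $P_f$, and replace the $\Delta_j$ by the $\Delta'_j$ as long as all of these are disks. If this never stopped, the periodic components would be increasing unions of disks.

Conversely, the image of each complementary component of $\Delta'_j$ contains $\Ch\setminus\Delta_{j+1}$. So each such component meets $J(f)$, and $B$ is perforated if there are at least two. Finally, a connected branched cover of a disk with at most one critical value is a disk.
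\end{proof}

\subsection{Straightening}
Our deformations are instances of the following standard construction.

\begin{lem}\label{str}
Let $g_t$ be smooth quasiregular maps of degree $d$, with uniformly bounded dilatation, depending continuously on $t$ in the $C^1$ topology. Suppose there are a nonempty compact set $S$ and an open set $Y$ disjoint from $S$ such that, for all $t$,
\begin{itemize}
\item[(a)] $g_t$ is holomorphic outside $S$, and no orbit of $g_t$ visits $S$ twice;
\item[(b)] $g_t(\ol Y)\subset Y$, and the orbits of the critical points and of the points of $S$ enter $Y$.
\end{itemize}
Then there are quasiconformal maps $\phi_t$, fixing three given points and continuous in $t$, such that the maps $f_t=\phi_t\circ g_t\circ\phi_t^{-1}$ are rational and hyperbolic. The map $\phi_t$ is conformal on any open set whose orbit avoids $S$.
\end{lem}

\begin{proof}
By (a), the Beltrami coefficients of the iterates $g_t^n$ stay uniformly away from $1$ in modulus, and are eventually constant at almost every point. Their limit $\mu_t$ is $g_t$-invariant. Let $\phi_t$ be the normalized solution for $\mu_t$. Then $f_t$ is rational, and it is hyperbolic by (b) and the Schwarz lemma. So almost every $z$ is not precritical and has $g_t^N(z)\in Y$ for some $N$. For such $z$ and for $t'$ near $t$, the value $\mu_{t'}(z)$ is the Beltrami coefficient of $g_{t'}^N$ at $z$, so $\mu_{t'}(z)\to\mu_t(z)$. Bounded convergence almost everywhere gives $\phi_{t'}\to\phi_t$.
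\end{proof}

We call $f_t$ the \emph{straightening} of $g_t$.

\subsection{Mapping scheme}
Let $f$ have excess zero. Let $\cU$ be the finite set of Fatou components that lie in non-perforated basins and meet the orbit of a critical point. Each $U\in\cU$ has a finite set $\cE(U)$ of ends; let $\cE$ be their disjoint union. The map $f$ induces self-maps of $\cU$ and of $\cE$, both denoted $\tau$. It has a degree $\delta(U)$ on each component and a degree $\delta(\alpha)$ at each end.

The \emph{mapping scheme} $\sigma$ of $f$ consists of these data, up to isomorphism, together with the periods $p_1,\dots,p_b$ of the perforated basins. It is constant on each hyperbolic component.

\section{Basins with two critical points}\label{two}

Let $B$ be a perforated basin of period $p$ with $n(B)=2$. By Lemma \ref{cycle}, its critical points are distinct and lie in one periodic component $\Omega$. Number them $c_1,c_2$. They are the only critical points of $F=f^p:\Omega\to\Omega$. Put $v_i=F(c_i)$ and let $a$ be the fixed point of $F$. We call $(\Omega,F,c_1,c_2)$ a \emph{bicritical basin}. The degree of $F$ may exceed two \cite{P}. We show that there is nevertheless a canonical quadratic model.

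\subsection{Traps}
A \emph{trap} is a simply connected domain $U$ with $a\in U\Subset\Omega$ and $F(U)\subset U$. It is \emph{full} if it contains $v_1$ and $v_2$. Write $U'$ for the component of $F^{-1}(U)$ containing $U$. If $U$ is not full, then $U'$ is simply connected, hence a trap.

We will use the following observation. If $U,V$ are traps and $n\geq0$, then the component of $U\cap F^{-n}(V)$ containing $a$ is a trap. Indeed, a Jordan curve in it bounds a disk $Q\subset U$. The set $F^n(Q)$ has its boundary in $V$ and omits $J(f)$. As $\Ch\setminus V$ is connected, $F^n(Q)\subset V$.

\begin{lem}\label{trap}
\begin{enumerate}
\item Full traps exist. If $U$ is full, then $U'$ is an annulus containing $c_1,c_2$, and $F:U'\to U$ has degree two.
\item Any two full traps are joined by a finite chain of full traps in which consecutive members are nested.
\end{enumerate}
\end{lem}

\begin{proof}
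(1) Pull back a small trap until it is full. For a full trap $U$, the Riemann--Hurwitz formula shows that $U'$ is either as claimed or a disk. Suppose it is a disk. The inclusion $U\setminus\{v_1,v_2\}\to U'\setminus\{v_1,v_2\}$ is a homotopy equivalence, so $F:U''\to U'$ has the same degree and critical points as $F:U'\to U$. Thus $U''$ is a disk. By induction $\Omega$ is an increasing union of disks, a contradiction.

(2) Fix a full trap $V$ and let $V_n$ be the component of $F^{-n}(V)$ containing $a$. Every full trap $U$ lies in some $V_n$. We join $U$ to $V$ by induction on $n$, the case $n=0$ being trivial.

Let $U^-$ be the component of $U\cap V_{n-1}$ containing $a$. It is a trap, and $F(U)\subset U^-$. If $U^-$ is full, apply the induction hypothesis to it. If not, $(U^-)'$ is a full trap with $U\subset(U^-)'\subset V_n$. Replace $U$ by $(U^-)'$ and repeat.

To see that this ends, take a trap $Q_0\subset U\cap V$, and let $Q_{j+1}$ be the component of $V\cap F^{-1}(Q_j)$ containing $a$. If $U\supset Q_j$, then $U^-\supset Q_j$ and $(U^-)'\supset Q_{j+1}$. So after $j$ replacements $U\supset Q_j$. For large $j$ we have $F^j(V)\subset Q_0$, hence $Q_j=V$ and $U\supset V$.
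\end{proof}

\subsection{The quadratic model}
A \emph{match} between two bicritical basins is a germ $e$ of conformal conjugacy at their fixed points which extends to an isomorphism of some full trap onto a full trap, respecting the numbered critical values.

Let $E\subset M_2$ be the \emph{escape locus}, where both critical points are attracted to the same attracting fixed point. The Fatou set of such a map is connected and perforated \cite[Lemma 8.2]{M1}. Let $E^{cm}$ be the corresponding space of maps with numbered critical points. A M\"obius symmetry fixing $c_1,c_2$ also fixes $v_1,v_2$. These are at least three points, since $c_1,c_2$ cannot both be periodic. So $\PSL$ acts freely on marked maps, and $E^{cm}$ is a manifold over which representatives can locally be chosen continuously.

\begin{pro}\label{match}
A match extends to every full trap $V$ and to $V'$. It maps $V$ isomorphically onto a full trap $W$, and $V'$ onto $W'$, respecting the numbering. Every bicritical basin is matched with the basin of exactly one $q\in E^{cm}$.
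\end{pro}

\begin{proof}
Let $e:U\to W$ be an isomorphism of full traps as in the definition. The maps $U'\to U$ and $W'\to W$ are double covers branched over corresponding points, so $e$ has two lifts $U'\to W'$. Since $e$ is a conjugacy, one of them agrees with $e$ on $U$. Thus $e$ extends to $U'$.

The conclusion passes to any full trap inside $U$ by restriction. If $V\supset U$, put $U_0=U$ and let $U_{j+1}$ be the component of $V\cap F^{-1}(U_j)$ containing $a$. These are full traps, $U_{j+1}\subset U_j'$, and $U_j=V$ for large $j$. So $e$ extends to them one after another. Lemma \ref{trap}(2) now gives the first assertion. In particular, matches can be composed.

For existence, take full traps $U_1\Subset U_2$ with analytic boundaries and $F(\ol U_2)\subset U_1$. Two large hyperbolic balls about $a$ in a full trap, with close radii, will do. Let $g=F$ on $\ol{U'_1}$. Let $g$ map each of the two complementary disks of $U_2'$ conformally onto $\Ch\setminus U_2$. On the two remaining annuli, interpolate by quasiconformal homeomorphisms onto $U_2\setminus\ol U_1$. Then $g$ has degree two. These annuli are mapped into the invariant disk $U_2\subset U_1'$, so no orbit visits them twice. Straightening gives $q\in E^{cm}$ and a match.

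For uniqueness, let $e$ match quadratic maps $q$ and $q^*$. Take a full trap $U$ with analytic boundary, compactly contained in another one. Here $U'=q^{-1}(U)$. Extend $e|_{U'}$ to a quasiconformal homeomorphism $\psi_0$ of $\Ch$. Since $q$ is univalent on each complementary disk of $U'$, there are lifts $\psi_n$ with $q^*\circ\psi_{n+1}=\psi_n\circ q$ and $\psi_n=e$ on $U'$. They have the same dilatation, and $\psi_{n+1}=\psi_n$ is conformal on $q^{-n}(U')$. Their limit is a quasiconformal conjugacy which is conformal off $J(q)$, hence M\"obius.
\end{proof}

We call $q$ the \emph{quadratic model} of the basin.

\subsection{Global topology of the escape locus}
The spaces $E$ and $E^{cm}$ were studied in \cite{R,GK,M1}. We need their topology in the following form.

\begin{pro}\label{escape}
There is a homeomorphism $E^{cm}\to\Sigma$ under which exchanging the critical points corresponds to $y\mapsto-y$.
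\end{pro}

\begin{proof}
The quadratic maps having a fixed point of multiplier $\lambda$ form a complex line, on which the product $w$ of the other two multipliers is a coordinate \cite[\S3]{M1}. For $\lambda\in\D$, the complement of $E$ in this line is its connectedness locus. This locus is the image of the Mandelbrot set under a holomorphic motion over $\D$ \cite{GK,BB}. Extending the motion to $\C$ by \cite{S}, we obtain a homeomorphism $(\lambda,t):E\to\D\times\C^*$. On the fiber $\lambda=0$, formed by the maps $z^2+c$, we have $w=4c$. So we may take $t:E\to\C^*$ homotopic to $1/w$.

The double cover $E^{cm}\to E$ is branched at the maps having a symmetry that exchanges the critical points. Such a symmetry is an involution fixing the attracting point. Normalizing it to $z\mapsto-z$, we find the maps $(z+1/z)/\lambda$ with $0<|\lambda|<1$. For these, $w=(2/\lambda-1)^2$. So the branch curve is the graph of a function $s:\D\setminus\{0\}\to\C^*$ of winding number two. The curve is closed in $E$, so $s(\lambda)$ tends to $0$ or to $\infty$ as $\lambda\to0$. Replacing $t$ by $1/\bar t$ if necessary, assume the former.

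In each fiber, move the radius $|s(\lambda)|$ to $|\lambda|^2$ by the piecewise linear radial homeomorphism that is the identity for $|t|\geq2\max(|s(\lambda)|,|\lambda|^2)$. The function $s(\lambda)/\lambda^2$ has a continuous argument, so a twist supported in $|t|\leq2|\lambda|^2$ then brings the curve to $t=\lambda^2$. Both maps extend by the identity over $\lambda=0$. Finally, divide $\lambda$ by $1-|\lambda|^2$ and $t$ by $(1-|\lambda|^2)^2$. This identifies $E$ with $\C\times\C^*$, and the branch curve with $t=\lambda^2$.

The first homology of the complement of this curve is generated by its meridian and by a circle in the fiber $\lambda=0$. Our cover is nontrivial on the meridian. It is trivial on the circle, since there exactly one critical point is fixed. The same is true of the cover $\Sigma\to\C\times\C^*$, so the two branched covers are isomorphic.
\end{proof}

\section{Model space}\label{mod}

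Fix the mapping scheme $\sigma$ of a degree $d$ hyperbolic map of excess zero.

\subsection{Algebraic models}
\begin{defi}
An \emph{algebraic model} $r$ assigns to each $U\in\cU$ a Riemann sphere $S_U$, distinct points $x_\alpha\in S_U$ with nonzero cotangent vectors $\xi_\alpha$ for $\alpha\in\cE(U)$, and a rational map $R_U:S_U\to S_{\tau U}$ of degree $\delta(U)$. We require that $R_U(x_\alpha)=x_{\tau\alpha}$, and that
$$R_U(z)=z^{\delta(\alpha)}+O(z^{\delta(\alpha)+1})$$
in local coordinates centered at these points with differentials $\xi_\alpha$ and $\xi_{\tau\alpha}$. For periodic $U$ there is a further point $o_U\neq x_\alpha$, with $R_U(o_U)=o_{\tau U}$. Let $\bA_\sigma$ be the set of models, up to isomorphisms of the spheres $S_U$.
\end{defi}

Counting degrees shows that the $x_\alpha$ are the only preimages of the marked points $x_\beta\in S_{\tau U}$.

We fix a coordinate $z$ on each $S_U$, starting from the cycles. Put a chosen end at $\infty$, with cotangent vector $d(1/z)$. This leaves a translation. If $U$ is periodic, put $o_U=0$. If $U$ has a second end, put a chosen one at $0$. In the remaining case $R_U$ is a monic polynomial, and we make it centered.

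\begin{lem}\label{affine}
The set $\bA_\sigma$ is a smooth affine variety of pure dimension $2d-2-2b$.
\end{lem}

\begin{proof}
In these coordinates, $\bA_\sigma$ is a closed subvariety of a product of spaces $\Rat_{\delta(U)}$, configuration spaces of $\C$, and copies of $\C^*$. All of these are affine.

For periodic $U$, the map $R_U$ is any monic polynomial vanishing at $0$, which gives a factor $\C^{\delta(U)-1}$. Add the other components one at a time, $U$ after $\tau U$, and write $\delta=\delta(U)$. Before normalization, the unknowns $R_U$ and $x_\alpha$ are subject to the vanishing of the derivatives of orders $0,\dots,\delta(\alpha)-1$ of $R_U$ at $x_\alpha$, in local coordinates. Varying $x_\alpha$ changes the last of these to first order, and not the others. The remaining equations number $\sum(\delta(\alpha)-1)\leq2\delta-2$. They are independent, because the variations of $R_U$ are the sections of a line bundle of degree $2\delta$, and these realize arbitrary jets of total length at most $2\delta+1$. The $\xi_\alpha$ are then determined up to roots of unity.

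So the variety stays smooth. After normalization, its dimension grows by $2\delta-2-\sum(\delta(\alpha)-1)$. By the Riemann--Hurwitz formula, this is the number of critical points in $U$. The components in $\cU$ contain $2d-2-2b$ critical points in all.
\end{proof}

The \emph{model space} is
$$\bM_\sigma=\bA_\sigma\times(E^{cm})^b.$$
We identify it with the affine variety $\bA_\sigma\times\Sigma^b$ by Proposition \ref{escape}.

\subsection{Markings and the map $\rho$}
Let $\omega:\D\to\C$ be the diffeomorphism $\omega(z)=z/(1-|z|^2)$. It commutes with rotations. We use it to turn $r\in\bA_\sigma$ into a holomorphic map $m_r$ of a Riemann surface $X_r=\bigsqcup X_U$ to itself.

If $U$ is periodic, write $R_U(z)=z\prod(z-\omega(a_i))$ and put
$$X_U=\D,\qquad m_r(z)=z\prod\frac{z-a_i}{1-\bar a_iz}\in X_{\tau U}.$$
Otherwise put $X_U=S_U\setminus\{x_\alpha\}\subset\C$. On $X_U$ let $m_r=\omega^{-1}\circ R_U$ if $\tau U$ is periodic, and $m_r=R_U$ if not. Give $X_U$ the complex structure pulled back from $X_{\tau U}$ by $m_r$. Its Beltrami coefficient $\nu_r$ is the pullback of that of $\omega^{-1}$ by a rational map. So $\nu_r$ has locally bounded dilatation, and is continuous in $r$ away from finitely many points.

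\begin{defi}
Let $f$ be hyperbolic with scheme $\sigma$. A \emph{marking} of $f$ consists of
\begin{itemize}
\item a model $r\in\bA_\sigma$ and a conformal isomorphism $e$ of $X_r$ onto the union of the components in $\cU(f)$, with $f\circ e=e\circ m_r$;
\item a numbering of the perforated basins, the $i$-th having period $p_i$, and of the two critical points in each.
\end{itemize}
\end{defi}

Let $\widetilde\cF_\sigma$ be the set of marked maps. We give it the topology of convergence of $f$, of $r$, of the numbered critical points, and of $e$ on compact sets. The group $\PSL$ acts on it properly, as it does on $\Rat_d$. It acts freely, since a symmetry of a marked map fixes the image of $e$ and the numbered critical orbits pointwise. Put $\cF_\sigma=\widetilde\cF_\sigma/\PSL$. Define $\rho:\cF_\sigma\to\bM_\sigma$ by sending a marked map to $(r,q_1,\dots,q_b)$, where $q_i$ is the quadratic model of the $i$-th perforated basin.

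Let $G_\sigma$ be the group of the following changes of marking: relabeling by an automorphism of $(\cU,\cE,\tau,\delta)$; renumbering the perforated basins and their critical points; and replacing each $\xi_\alpha$ by $\zeta_\alpha\xi_\alpha$, where $\zeta_\alpha\in\C^*$ and $\zeta_\alpha^{\delta(\alpha)}=\zeta_{\tau\alpha}$. Every cycle has degree at least two, so the $\zeta_\alpha$ are roots of unity and $G_\sigma$ is finite. On a periodic component, the last change rotates the coordinate. Since $\omega$ commutes with rotations, each $g\in G_\sigma$ induces a conformal conjugacy $X_r\to X_{g\cdot r}$. Thus $G_\sigma$ acts continuously on $\widetilde\cF_\sigma$ and algebraically on $\bM_\sigma$, and $\rho$ is equivariant.

\begin{lem}\label{mark}
Every hyperbolic map with scheme $\sigma$ has a marking, and $G_\sigma$ acts simply transitively on its markings.
\end{lem}

\begin{proof}
Identify each periodic $U$ with $\D$, with the periodic point at $0$. Then $f$ is given by Blaschke products of the above form, up to unimodular constants. Since each cycle has degree at least two, we can rotate the coordinates to make all these constants $1$.

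If $U$ first lands on a periodic component at time $n\geq1$, then $\omega\circ f^n:U\to\C$ is a finite branched covering. With the complex structure pulled back from $\C$, the planar surface $U$ is a finitely punctured sphere. The maps induced by $f$ become rational. Choosing the $\xi_\alpha$ successively gives a marking.

Two markings differ by a conformal conjugacy $X_r\to X_{r'}$, which after relabeling preserves components and ends. On periodic components it consists of rotations that match the zeros and the normalizations of the Blaschke products. These rotations also conjugate the polynomials $R_U$. On the other components the conjugacy is then holomorphic for the structures of the spheres $S_U$, hence M\"obius. It multiplies the $\xi_\alpha$ by constants satisfying $\zeta_\alpha^{\delta(\alpha)}=\zeta_{\tau\alpha}$. Together with the two numberings, it determines a unique element of $G_\sigma$.
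\end{proof}

\subsection{Cores}
Locally, both kinds of models can be described on one fixed surface.

\begin{defi}
A \emph{core} is a triple $(X,K,m)$. Here $X$ is a finite disjoint union of bounded plane domains, and $m:X\to X$ is holomorphic with exactly $2d-2$ critical points. The set $K$ is compact and meets each component of $X$ in a connected, smoothly bounded subsurface. We require that ${\rm int}\,K$ contain $m(K)$ and the critical values, and that $m^{-1}(K)$ be compact. A \emph{realization} is a map $f\in\Rat_d$ with a univalent map $e:X\to\Ch$ such that $f\circ e=e\circ m$.
\end{defi}

In a realization, all critical values of $f$ lie in $e(K)$, which is mapped into its own interior. So $f$ is hyperbolic and its attracting cycles lie in ${\rm int}\,e(K)$.

\begin{lem}\label{core}
Each $u_0\in\bM_\sigma$ has a neighborhood $N$ and cores $(X,K,m_u)$, $u\in N$, with $X,K$ fixed and $m_u$ continuous in $u$, such that:
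\begin{enumerate}
\item every marked map with model $u$ restricts to a realization of $m_u$;
\item if $f\in\Rat_d$ and $e$ is a univalent conjugacy from $m_u$ to $f$, defined near $m_u^{-1}(K)$, then $f$ has scheme $\sigma$ and $e$ determines a marking of $f$ with model $u$. This marking is continuous in $(u,f,e)$, and the construction is inverse to (1).
\end{enumerate}
\end{lem}

\begin{proof}
The core is the disjoint union of one piece for each factor of $\bM_\sigma$.

\step{1}{The factor $\bA_\sigma$.}
Let $r_0$ be the first coordinate of $u_0$. Choose a compact $K\subset X_{r_0}$ whose complement consists of disjoint collars of the ends, and whose interior contains $m_{r_0}(K)$ and the critical values. To do so, start from the components farthest from the cycles, and use round disks and the Schwarz lemma in the periodic ones. The complement of $m_{r_0}^{-1}(K)$ also consists of collars. Let $X$ be a thin neighborhood of $m_{r_0}^{-1}(K)$, so that $m_{r_0}(X)\Subset X$.

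On each plane, let $\chi_r$ be the normalized quasiconformal map with coefficient $\nu_r$ on a fixed compact neighborhood of $\ol X$, and $0$ elsewhere. For $r$ near $r_0$, the map $j_r=\chi_r^{-1}\circ\chi_{r_0}$ is a conformal embedding $X\to X_r$, continuous in $r$. Put $m_u=j_r^{-1}\circ m_r\circ j_r$. Assertion (1) is clear for this piece.

For (2), identify $X$ with $j_r(X)$ and put $O_n=m_r^{-n}({\rm int}\,K)$. These sets exhaust $X_r$, and each $O_n\setminus O_{n-1}$ consists of collars. Suppose $e$ is a univalent conjugacy on $O_n$, as it is for $n=1$. By properness, the components of $e(O_n)$ are components of $f^{-1}(e(O_{n-1}))$. The collars $e(O_n\setminus O_{n-1})$ contain no critical value of $f$. Hence the isomorphism of branched covers over $O_{n-1}$ extends uniquely over $O_n$, and distinct components stay distinct. This extends $e$ univalently to $O_{n+1}$, continuously in the data.

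We obtain a univalent conjugacy on $X_r$, and $e(X_U)$ is a component of $f^{-1}(e(X_{\tau U}))$. For periodic $U$, the set $e(X_U)$ therefore contains the successive pullbacks of a small disk around its attracting point. So it is a whole Fatou component, and then so are all the others.

\step{2}{A factor $E^{cm}$, of period $p$.}
Choose representatives $q$ continuously near $q_0$, with $\infty\in J(q_0)$. Take smoothly bounded full traps $U_1\Subset\dots\Subset U_p\Subset V\Subset W$ for $q_0$ with $q_0(\ol W)\subset U_1$. They remain full traps for $q$ near $q_0$. Let $X_p=q_0^{-1}(V)\supset W$, and let $X_1,\dots,X_{p-1}$ be copies of $W$. Let $m_u$ be $q:X_p\to X_1$, and the inclusion $X_j\to X_{j+1}$ for $j<p$. Put $K\cap X_j=\ol U_j$.

If a basin of $f$ has quadratic model $q$, then by Proposition \ref{match} the match $e$ extends to $q^{-1}(W)\supset X_p$. On $X_j$, $j<p$, define $e$ by composing $e|_W$ with the branch of $f^{-(p-j)}$ along the attracting cycle. This branch exists because the other periodic components contain no critical point. This proves (1).

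In (2), the sets $e(U_j)$ surround an attracting cycle of period $p$ which attracts exactly two critical points. The annulus $e(q^{-1}(U_1))$ is a component of $f^{-1}(e(U_1))$, so the basin is perforated by Lemma \ref{cycle}. The map $e$ is a match, so the quadratic model is $q$.
\end{proof}

\section{The local covering property of $\rho$}\label{loc}

\begin{pro}\label{local}
The map $\rho$ is a local homeomorphism. The projection $\widetilde\cF_\sigma\to\Rat_d$ is a $G_\sigma$-covering of the set of hyperbolic maps with scheme $\sigma$. In particular, $\cF_\sigma/G_\sigma$ is homeomorphic to $\cH_\sigma$.
\end{pro}

\begin{proof}
Take a marked map $f$ with model $u_0$, and cores as in Lemma \ref{core}. Identify $X$ with its image in the dynamical sphere, in a coordinate with $\infty\in J(f)$. Choose compact neighborhoods $L\Subset L^+$ of $m_{u_0}^{-1}(K)$ in $X$, so close to it that $f(L^+)\subset{\rm int}\,L$. Let $\chi$ be a smooth function equal to $1$ on $L$ and supported in $L^+$. Put
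$$g_u=f+\chi\cdot(m_u-m_{u_0}).$$
All critical points of $f$ lie in ${\rm int}\,L$. So for $u$ near $u_0$, Lemma \ref{str} applies with $Y={\rm int}\,L$ and $S=L^+\setminus Y$. On $Y$, the map $\phi_u$ is a conformal conjugacy from $m_u$ to the straightening $f_u$. Lemma \ref{core}(2) gives a continuous map $s:N\to\widetilde\cF_\sigma$ on a neighborhood $N$ of $u_0$, such that $s(u)$ has model $u$ and $s(u_0)$ is the given marked map.

The map $N\times\PSL\to\widetilde\cF_\sigma$, $(u,h)\mapsto h\cdot s(u)$, is continuous and injective. The finite group $G_\sigma$ acts freely on the Hausdorff space $\widetilde\cF_\sigma$, and by Lemma \ref{mark} its orbits are the fibers over $\Rat_d$. So the composition $N\times\PSL\to\Rat_d$ is injective near $(u_0,id)$. Both sides are manifolds of real dimension $4d+2$. By invariance of domain, the composition is a homeomorphism near $(u_0,id)$ onto an open set.

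Thus a continuous local section of $\widetilde\cF_\sigma\to\Rat_d$ passes through every point. Its finitely many $G_\sigma$-translates are disjoint, relatively closed, and exhaust the fibers. Hence they are open, and the projection is a covering. It follows that $(u,h)\mapsto h\cdot s(u)$ is a chart on $\widetilde\cF_\sigma$. In this chart $\rho$ is given by $u$.
\end{proof}

\section{The finiteness property of $\rho$}\label{fin}

We now show that rational maps cannot degenerate while their models converge.

\begin{pro}\label{compact}
Let $(X,K,m_n)$ be cores converging locally uniformly to a core $(X,K,m)$, and let $(f_n,e_n)$ realize $m_n$. After M\"obius conjugations, a subsequence of $f_n$ converges to a hyperbolic map in $\Rat_d$.
\end{pro}

\begin{proof}
Put $K_n=e_n(K)$ and give each component of $\Ch\setminus K_n$ its hyperbolic metric. Throughout, $n$ is large and $C$ denotes constants independent of $n$. The annulus $\{1<|z|<R\}$ has modulus $\frac1{2\pi}\log R$.

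\step{1}{Suppose that, in some M\"obius coordinate, $K_n$ contains $0,\infty$ and misses $A=\{1<|z|<R\}$. Then the values of $\log|z|$ on $A\cap f_n^{-1}(K_n)$ lie in at most $C$ intervals of length at most $C$.}

Let $K'\subset X$ be a compact neighborhood of $m^{-1}(K)$. Cover $K$ by finitely many round disks $B_i$, so small that the doubled disks $2B_i$ lie in $X$ and miss $m_n(\partial K')$. Each component $Q$ of $f_n^{-1}(e_n(2B_i))$ is contained in $e_n(K')$ or disjoint from it. In the second case $Q$ omits $0$, $\infty$ and the critical points. So it is a univalent image of $2B_i$, and by the Koebe distortion theorem $\log|z|$ has bounded oscillation on the image of $B_i$. There are boundedly many such $Q$.

It remains to treat $e_n(K'\cap X_j)$ for each component $X_j$ of $X$. If $e_n(X_j)$ omits $0$ and $\infty$, the Koebe theorem again bounds the oscillation. Suppose it contains $0$. Since $K\cap X_j$ is connected, $|e_n|\leq1$ on this set, and $e_n(X_j)$ omits $\infty$. The Koebe theorem then gives $|e_n|\leq C$ on $K'\cap X_j$. The case of $\infty$ is symmetric.

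\medskip
Fix a universal $\ell_0>0$ such that closed geodesics shorter than $\ell_0$ are multiples of pairwise disjoint simple ones. Let $\Gamma$ be the set of these simple geodesics in $\Ch\setminus K_n$. Its size is bounded in terms of $K$. Define the matrix
$$T_{\gamma\eta}=\sum_{\gamma'}\frac1{\deg(f_n:\gamma'\to\eta)},\qquad\gamma,\eta\in\Gamma,$$
the sum being over the components $\gamma'$ of $f_n^{-1}(\eta)$ homotopic to $\gamma$ in $\Ch\setminus K_n$. Only finitely many matrices $T$ can occur.

\step{2}{The spectral radius of $T$ is less than one.}

Take disjoint annuli of some modulus $\epsilon>0$ around the curves of $\Gamma$. Their $k$-th preimages include disjoint annuli homotopic to $\gamma$, of total modulus at least $\epsilon(T^k\mathbf 1)_\gamma$. These lie in $\Ch\setminus f_n^{-k}(K_n)$, which decreases to $J(f_n)$, so their spherical area tends to zero. Each side of $\gamma$ contains a component of $K_n$, so curves homotopic to $\gamma$ have spherical length bounded below. The length--area inequality gives $T^k\mathbf 1\to0$.

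\step{3}{The lengths of closed geodesics in $\Ch\setminus K_n$ are bounded below.}

Put $w_\gamma=\pi/\ell(\gamma)$ for $\gamma\in\Gamma$. Place $0$ and $\infty$ in $K_n$, on opposite sides of $\gamma$. If $w_\gamma$ is large, the collar of $\gamma$ contains a round annulus centered at $0$ of modulus at least $w_\gamma-C$ \cite[Chapter 2]{Mc2}. Remove the intervals of Step 1, and discard the remaining round annuli of modulus at most $\pi/\ell_0$. Those left have total modulus at least $w_\gamma-C$.

Each of them is homotopic in $\Ch\setminus f_n^{-1}(K_n)$ to a geodesic $\gamma'$ of that surface shorter than $\ell_0$. The covering $f_n:\Ch\setminus f_n^{-1}(K_n)\to\Ch\setminus K_n$ is a local isometry, so $\gamma'$ is a component of $f_n^{-1}(\eta)$ for some $\eta\in\Gamma$. By the Gr\"otzsch inequality, the annuli homotopic to $\gamma'$ have total modulus at most $\pi/\ell(\gamma')=w_\eta/\deg(f_n|_{\gamma'})$. Hence
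$$w\leq Tw+C\mathbf 1.$$
By Step 2, $w\leq C(I-T)^{-1}\mathbf 1$, and this is bounded independently of $n$.

\step{4}{Convergence.}

Normalize $e_n$ to send three given points of one component of $X$ to $0,1,\infty$. Along a subsequence, it converges on this component to a univalent map. On the other components it omits a fixed disk, so we may assume it converges there too, to univalent or constant maps.

Suppose one limit is a constant $z_0$. By Hurwitz's theorem, $z_0$ is not in the image of any univalent limit. So there are annuli around $z_0$, with moduli tending to infinity, which miss $K_n$ and separate it. This contradicts Step 3. Hence $e_n$ converges to a univalent map $e:X\to\Ch$.

Along a further subsequence, $f_n$ converges off a finite set to a rational map $f$ of degree at most $d$, and $f\circ e=e\circ m$. So $f$ has $2d-2$ critical points in $e(X)$. It therefore has degree $d$, and $f_n\to f$ in $\Rat_d$. It realizes $m$, so it is hyperbolic.
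\end{proof}

\section{Global topology: excess zero}\label{zero}

\begin{proof}[Proof of Theorem \ref{cover}]
Take a sequence in $\cF_\sigma$ whose models converge. By Lemma \ref{core}(1) and Proposition \ref{compact}, a subsequence of suitable representatives converges to a hyperbolic map. The limit has scheme $\sigma$, since the scheme is locally constant. By Proposition \ref{local}, a further subsequence converges in $\cF_\sigma$. So $\rho$ is proper. A proper local homeomorphism between manifolds is a finite covering of a union of components. Since $\bM_\sigma$ has finitely many components, so do $\cF_\sigma$ and $\cH_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By the Riemann existence theorem \cite[XII, Th\'eor\`eme 5.1]{SGA}, the category of finite topological coverings of a complex algebraic variety is equivalent to that of its finite \'etale coverings. So $\cF_\sigma$ is a variety, finite over $\bM_\sigma$ and hence affine, and $G_\sigma$ acts on it algebraically. The quotient of an affine variety by a finite group is affine. Thus $\cH_\sigma$ is homeomorphic to an affine variety, and so is each of its components.
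\end{proof}

When the tower of multiply connected components has height one, the model variety is a product.

\begin{cor}\label{explicit}
Suppose $\ex(\cH)=0$ and every multiply connected $U\in\cU$ maps onto a disk. Then $\cH$ is a finite quotient of a finite cover of
$$\C^{i}\times(\C^*)^{j}\times\prod_{U:\ |\cE(U)|\geq4}\mathcal M_{0,|\cE(U)|}$$
for some $i,j$, where $\mathcal M_{0,k}$ is the moduli space of $k$ numbered points on the sphere. If these components $U$ are $n$ annuli, and there are $b$ perforated basins, then $\cH$ is a finite quotient of $\mathbb R^{4d-4-n-2b}\times\mathbb T^{n+2b}$.
\end{cor}

\begin{proof}
A simply connected $U$ contributes an affine space to $\bA_\sigma$. If $U$ has $k\geq2$ ends, expand $R_U$ in partial fractions. The leading coefficients are determined by the $\xi_\alpha$, and the other $\delta(U)-k+1$ coefficients are free. So $U$ contributes $\C^{\delta(U)-1}\times\C^*$ if $k=2$, and $\C^{\delta(U)-k+1}\times(\C^*)^k\times\mathcal M_{0,k}$ if $k\geq3$. The surface $\Sigma$ is doubly covered by $(\C^*)^2$, through
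$$(x,z)\mapsto(\lambda,t,y)=\big(\tfrac12(x+z^2/x),\ z^2,\ \tfrac z2(x-z^2/x)\big).$$
Finally, a connected finite cover of $\C^i\times(\C^*)^j$ is homeomorphic to $\C^i\times(\C^*)^j$.
\end{proof}

\section{The winding of multipliers}\label{mult}

We prove Theorem \ref{wind}. Let $h_t$, $0\leq t\leq1$, be a smooth isotopy supported in ${\rm int}\,A$, with $h_0=id$, such that $h_t(v)$ is a loop going once around $A$. Put
$$g_t=h_t\circ f\ \text{ on }D',\qquad g_t=f\ \text{ elsewhere}.$$
Since $f^n(A)\cap A=\emptyset$, Lemma \ref{str} applies, with $Y$ a small neighborhood of the attracting cycles. The straightenings $f_t$ form the path obtained by \emph{dragging $v$ around $A$}. Choose the coordinate so that $0,1,\infty\in Y$ and $\infty$ is neither critical nor in $P_f$. Normalize $\phi_t$ to fix $0,1,\infty$, and put $\psi=\phi_1$.

\step{1}{The path is closed.}

The disk $\ol{D'}$ misses $P_f$, because $\ol D$ misses $f(P_f)$. So the components of the sets $f^{-n}(D')$, $n\geq0$, are Jordan domains mapped univalently onto $D'$. Their closures miss $P_f$, and their diameters tend to zero. Their boundaries are pairwise disjoint, since $f^n(\partial D)\cap\partial D=\emptyset$. So any two are nested or have disjoint closures.

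Let $Q_i$ be the maximal ones and put $W=\Ch\setminus\bigcup Q_i$. The disk $D'$ is maximal, since the orbit of $v$ avoids $D'$. The set $W$ is forward invariant. It contains $P_f$, $Y$, the curves $\partial Q_i$, the poles of $f$, and all critical points except $c$.

The map $h_1$ fixes $v$, so it lifts to a homeomorphism $\kappa_0$ of $D'$ that is the identity near $\partial D'$. Extend $\kappa_0$ by the identity, so that $g_1=f\circ\kappa_0$. Let $\kappa_n$ be the lift of $\kappa_0$ by $f^n$ supported in $f^{-n}(D')$. Put $\psi_0=id$ and $\psi_n=\kappa_{n-1}\circ\dots\circ\kappa_0$. Then
$$f\circ\psi_{n+1}=\psi_n\circ g_1,\qquad f^n\circ\psi_n=g_1^n.$$
So $\psi_n$ has the Beltrami coefficient of $g_1^n$, and it fixes $0,1,\infty$. Therefore $\psi_n\to\psi$ and $f\circ\psi=\psi\circ g_1$. This says that $f_1=f$.

Moreover, $\psi$ is the identity on $W$, fixes $c$, and preserves each $Q_i$. It preserves $J(f)$ and commutes with $f$ there.

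\step{2}{Linking numbers.}

For distinct $x,y\in\C$, let $\theta(x,y)$ be the total increment of $\arg(\phi_t(x)-\phi_t(y))$ for $0\leq t\leq1$. It is the unique continuous argument of $(\psi(x)-\psi(y))/(x-y)$ vanishing at $(0,1)$. So it can be computed with any isotopy from $id$ to $\psi$ fixing $0,1,\infty$. Use the Alexander isotopy in each $Q_i$, fixing $c$ in $D'$. These fit together because ${\rm diam}\,Q_i\to0$.

Let $y\in W\cup\{c\}$. We find that $\theta(x,y)=0$ for $x\in W$. If $x\in Q_i$ and $y\notin Q_i$, then $\theta(x,y)=a(\psi(x))-a(x)$, where $a$ is a branch of $\arg(\cdot-y)$ on $Q_i$. Hence
\begin{equation}\label{sum}
\sum_{x\in Z}\theta(x,y)=0
\end{equation}
for every finite $\psi$-invariant set $Z\subset\C\setminus\{y\}$, provided $Z\cap D'=\emptyset$ when $y=c$.

Let $Z_n$ be the set of fixed points of $f^n$ in $J(f)$, and $Z_n'=Z_n\cap D'$. Both are $\psi$-invariant. We claim that
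\begin{equation}\label{half}
\sum_{x\in Z'_n}\theta(x,c)=\pi\,\#Z_n'.
\end{equation}
On $\ol{D'}$ write $f(x)-v=(x-c)^2e^{u(x)}$ with $u$ continuous. For $y\in\ol D\setminus\{v\}$, let $\eta(y)$ be the total increment of $\arg(h_t(y)-h_t(v))$. Then $\eta=0$ on $\partial D$ and $\eta=2\pi$ on $J(f)\cap D$. From $f\circ\psi=\psi\circ h_1\circ f$ we get, for $x\in\ol{D'}\setminus\{c\}$,
$$2\theta(x,c)+{\rm Im}\big(u(\psi(x))-u(x)\big)=\theta\big(h_1(f(x)),v\big)+\eta(f(x)).$$
Indeed, both sides are continuous arguments of $(f(\psi(x))-v)/(f(x)-v)$, and both vanish on $\partial D'$. Now sum over $Z'_n$. The terms in $u$ cancel, since $\psi$ permutes $Z_n'$. The map $h_1$ is the identity on $J(f)$, and $f$ maps $Z_n'$ bijectively onto a $\psi$-invariant set. So the first term on the right sums to zero by \eqref{sum}. This proves \eqref{half}.

\step{3}{The winding number.}

Let $c_i$ be the critical points and $p_j$ the poles of $f$. They are finite, the poles are simple, and they are also the critical points and poles of every $g_t$. Therefore
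\begin{equation}\label{der}
f_t'(\phi_t(x))=C_t\,\frac{\prod_i(\phi_t(x)-\phi_t(c_i))}{\prod_j(\phi_t(x)-\phi_t(p_j))^2},\qquad C_t\in\C^*.
\end{equation}
First take a generic point $x\in Y$. The map $\phi_t$ is conformal on $Y\subset W$, and the increment of $\arg\phi_t'(x)$ is $\lim_{y\to x}\theta(x,y)=0$. The same holds at $f(x)$. By the chain rule, the argument of the left side of \eqref{der} has increment zero. All $\theta(x,c_i)$ and $\theta(x,p_j)$ vanish. So $\arg C_t$ has increment zero.

Now $\Lambda_n(f_t)=\prod_{x\in Z_n}f_t'(\phi_t(x))$. By \eqref{der}, \eqref{sum} and \eqref{half}, the increment of its argument is
$$\sum_{x\in Z_n}\Big(\sum_i\theta(x,c_i)-2\sum_j\theta(x,p_j)\Big)=\sum_{x\in Z_n'}\theta(x,c)=\pi\,\#Z_n'.$$
This proves Theorem \ref{wind}. \qed

\section{Global topology: positive excess}\label{pos}

Fix a hyperbolic component $\cH$ and an integer $1\leq k\leq\ex(\cH)$.

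\subsection{Two critical values suffice to perforate a basin}

\begin{lem}\label{normal}
There is a map $f$ in $\cH$ with the following properties. It has $2d-2$ distinct critical values, none of them in $f(P_f)$. Each perforated basin has a cycle of disks $\Delta_j$ such that $\Delta_0'$ is multiply connected and $\bigcup\ol\Delta_j$ contains exactly two critical values.
\end{lem}

\begin{proof}
Start with a map having $2d-2$ distinct critical values. In a perforated basin, take a cycle of disks with $\Delta_0'$ multiply connected.

\step{1}{Two critical values are joined by an arc $\beta\subset\Delta_1$ whose preimage in $\Delta_0'$ contains a Jordan curve.}

This is the classical argument of L\"uroth and Clebsch. Join a base point to the critical values of $f:\Delta_0'\to\Delta_1$ by arcs that are otherwise disjoint. In cyclic order, they determine transpositions $t_1,t_2,\dots$ of the sheets. The graph with the sheets as vertices and the $t_i$ as edges is connected and has Euler characteristic $\chi(\Delta_0')\leq0$. So it contains a cycle. Choose the arcs and the cycle to minimize its length.

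Suppose the length is at least three. Among pairs of edges of the cycle with a common vertex, take $t_i=(ab)$ and $t_j=(bc)$ with $j-i>0$ least. By changing the arcs, we can move $t_j$ to position $i+1$, at the cost of conjugating the intermediate transpositions by $t_j$. The intermediate edges of the cycle are disjoint from $t_j$, so they do not change. A further change replaces $(ab),(bc)$ by $(ac),(ab)$, and this shortens the cycle.

So the length is two. Two arcs then carry the same transposition, and we take their union as $\beta$. We may assume that $\beta$ meets no other critical value of $f$.

\step{2}{Moving the attracting cycle.}

Let $\Delta_1^*\Subset\Delta_1$ be a thin disk around $\beta$, and let $B_0$ be the component of its preimage containing that Jordan curve. Then $B_0$ is an annulus. For $j\neq1$, let $\Delta_j^*\Subset\Delta_j$ be a small disk away from the critical values, and let $B_{j-1}\subset\Delta'_{j-1}$ be a component of its preimage.

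There is a smooth isotopy $\kappa_t$, compactly supported in $\bigcup\Delta_j'$ and conformal near $\bigcup\ol\Delta_j$, with $\kappa_0=id$ and $\kappa_1(\ol\Delta_j)\subset B_j$. To build it, shrink a neighborhood of $\ol\Delta_j$ radially in a Riemann coordinate, slide the result along a path by M\"obius maps, and apply the isotopy extension theorem.

The maps $g_t=f\circ\kappa_t$ send $\Delta_j'$ onto $\Delta_{j+1}$ and are holomorphic on $\Delta_j$. So Lemma \ref{str} gives a path in $\cH$. The critical values of $g_1$ are those of $f$, and $g_1(\ol{\Delta_j^*})\subset\Delta_{j+1}^*$. The component of $g_1^{-1}(\Delta_1^*)$ containing $\Delta_0^*$ is the annulus $\kappa_1^{-1}(B_0)$. So the straightening of $g_1$ has the required cycle of disks.

This deformation is conformal on the other basins, so we can treat the perforated basins in turn. The properties obtained are open. Maps without critical orbit relations are dense in $\Rat_d$, so a small perturbation finishes the proof.
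\end{proof}

\subsection{Holes}
Take $f$ as in Lemma \ref{normal}. There are $\ex(\cH)$ critical values in the perforated basins outside the cycles of disks. Choose $k$ of them, $v_1,\dots,v_k$.

We form a finite union $Y_0$ of Jordan domains with disjoint closures in the Fatou set. It consists of
\begin{itemize}
\item the above cycles of disks and small cycles of disks in the other basins, adjusted so that their boundaries avoid $P_f$;
\item small disks around the remaining points of $P_f\setminus\{v_1,\dots,v_k\}$;
\item for each $j$, a small disk very close to $v_j$ whose closure omits $v_j$.
\end{itemize}
Choosing the radii successively, we arrange that $f(\ol Y_0)\subset Y_0$. Let $Y_{n+1}$ be the union of the components of $f^{-1}(Y_n)$ that meet $Y_n$. Then $\ol Y_n\subset Y_{n+1}$, and every component of $Y_n$ contains a disk of $Y_0$.

Suppose that all $v_j$ lie outside $\ol Y_n$, so that $Y_0,\dots,Y_{n+1}$ are bounded by disjoint Jordan curves. Let $\gamma$ be a boundary curve of $Y_n$, and let $T(\gamma)$ be the component of $Y_{n+1}\setminus\ol Y_n$ adjacent to it. The \emph{hole} $D(\gamma)$ is the side of $\gamma$ containing $T(\gamma)$. The \emph{children} of $\gamma$ are the boundary curves of $T(\gamma)$ that lie on $\partial Y_{n+1}$. The \emph{type} of $\gamma$ is the disk $\Delta$ of $Y_0$ with $f^n(\gamma)=\partial\Delta$. Write $\Delta^+$ for the disk of $Y_0$ containing $f(\Delta)$.

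\begin{lem}\label{holes}
\begin{enumerate}
\item Every hole meets $J(f)$.
\item The holes of the children of $\gamma$ are disjoint and lie in $D(\gamma)$. If $D(\gamma)\cap Y_n=\emptyset$, they cover $J(f)\cap D(\gamma)$.
\item A curve of type $\Delta$ has a child of type $\Delta^+$. It has at least two if $\Delta$ is the disk $\Delta_0$ of a perforated basin.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set $f^n(D(\gamma))$ has its boundary in $\partial\Delta$ and contains points outside $\ol\Delta$. So it contains $J(f)$.

(2) These holes are complementary components of $\ol{T(\gamma)}$. If $D(\gamma)\cap Y_n=\emptyset$, then $\gamma$ and its children are the only boundary curves of $T(\gamma)$.

(3) If $n=0$, then $T(\gamma)$ is a component of $f^{-1}(\Delta^+)$ with finitely many closed disks removed, and the claim is clear. If $n\geq1$, the component of $f^{-1}(T(f(\gamma)))$ adjacent to $\gamma$ lies in $T(\gamma)$. It has a boundary curve over each child of $f(\gamma)$. That curve is a child of $\gamma$, of the same type as its image. Now use induction.
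\end{proof}

A \emph{position of depth $n$} consists of such a map, with its set $Y_0$ containing all critical values except $v_1,\dots,v_k$, and of boundary curves $\gamma_j$ of $Y_n$ with $v_j\in T(\gamma_j)$. The small disks next to the $v_j$ give a position of depth $0$.

\begin{lem}\label{move}
Given a position of depth $n$ and a child $\gamma_j^+$ of each $\gamma_j$, we can deform $f$ within $\cH$ to a position of depth $n+1$ with curves $\gamma_j^+$. Up to conjugacy by the straightening map, the sets $Y_0,\dots,Y_{n+1}$, the Julia set, and the dynamics on them are unchanged.
\end{lem}

\begin{proof}
Join each $v_j$ to $\gamma_j^+$ through $T(\gamma_j)$, by disjoint arcs. The arcs miss $\ol Y_n$. Their images lie in $\ol Y_n$, which is mapped into $Y_n$. So a small compact neighborhood $S_0$ of the arcs misses $\ol Y_n$ and all its own forward images.

Let $h_t$ be a smooth isotopy, supported in $S_0$, that moves each $v_j$ along its arc to a point just beyond $\gamma_j^+$. Lemma \ref{str} applies to $g_t=h_t\circ f$, with $S=f^{-1}(S_0)$ and $Y=Y_0$. We have $g_1^{-1}(Y_m)=f^{-1}(Y_m)$ for $m\leq n$. Also $g_1=f$ near $J(f)$ and on a neighborhood of $\ol Y_{n+1}$ that depends only on $S_0$. If $h_1(v_j)$ is close enough to $\gamma_j^+$, it lies in a collar of $\gamma_j^+$ that $g_1$ maps into $Y_{n+1}$. Hence it lies in the new $T(\gamma_j^+)$.
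\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
Fix $N\geq1$. We apply Lemma \ref{move} repeatedly, and write $D_j=D(\gamma_j)$. The holes only shrink as we go.

By Lemma \ref{holes}(3), we can steer each $\gamma_j$ in finitely many moves to a curve with two children, whatever is done with the other curves. One of these children has a hole containing at most half of any given finite subset of $D_j$. So we can expel any finite set from $D_j$.

\step{1}{Isolating the critical values.}

Expel from every $D_j$ the periodic points in $J(f)$ of period at most $N$, and one chosen point of each disk of $Y_0$. From now on, if $n$ is the current depth, each $D_j$ misses $Y_n$ and is a component of $\Ch\setminus\ol Y_n$. Two such holes coincide or have disjoint closures. If two coincide, steer them together to a curve with two children and separate them there.

Thus we may assume that the $\ol D_j$ are disjoint. Each contains just one critical value, $v_j$. Let $D_j'$ be the component of $f^{-1}(D_j)$ of degree two.

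\step{2}{Separating the periods.}

Put $n_0=N$. For $j=1,\dots,k$ in turn, do the following. Expel from $D_j,\dots,D_k$ the periodic points in $J(f)$ of period at most $n_{j-1}$. By Lemma \ref{holes}(1), $D_j'$ contains a repelling periodic point $x_j$. Its period $n_j$ exceeds $n_{j-1}$.

In all later moves, choose the child of $\gamma_j$ whose hole contains $f(x_j)$. It exists by Lemma \ref{holes}(2). The new $D_j'$ is the whole preimage of the new $D_j$ inside the old $D_j'$, so it still contains $x_j$.

\step{3}{The torus.}

In the final position, of depth $n$, take a closed annulus $A_j\subset T(\gamma_j)\cup\gamma_j$ having $\gamma_j$ as a boundary curve and containing $v_j$ in its interior. The sets $f(A_j)$ and $f(P_f)$ lie in the forward invariant set $Y_n$, which misses every $\ol D_j$. So each pair $(D_j,A_j)$ satisfies the hypotheses of Theorem \ref{wind}.

Drag all the $v_j$ at once: for $t\in[0,1]^k$, put $g_t=h^j_{t_j}\circ f$ on $D_j'$ and $g_t=f$ elsewhere, where $h^j$ drags $v_j$ around $A_j$. Let $f_t$ be the straightenings, normalized as in Section \ref{mult}. The maps $\phi_t$ are conformal on $Y_{n+1}$, which contains every $A_j$.

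Fix all coordinates except $t_j$. The map $f_t$ with $t_j=0$ again satisfies the hypotheses of Theorem \ref{wind}, for the images of $D_j$ and $A_j$ under $\phi_t$. Varying $t_j$ drags its critical value around that annulus. So $t_j=0$ and $t_j=1$ give the same rational map, and we obtain a continuous map
$$\Theta_N:\mathbb T^k\to\cH.$$

Let $[\Lambda_m]\in H^1(\cH;\mathbb Q)$ be the class defined by $\Lambda_m:\cH\to\C^*$. By Theorem \ref{wind},
$$\Theta_N^*[\Lambda_m]=\sum_jw_{mj}\,[dt_j],\qquad w_{mj}=\tfrac12\,\#\{x\in J(f)\cap D_j';\ f^m(x)=x\}.$$
By construction, $w_{mj}=0$ for $m\leq n_{j-1}$, and $w_{n_jj}>0$. The matrix $(w_{n_ij})$ is therefore triangular and invertible. So the class $[\Lambda_{n_1}]\cup\dots\cup[\Lambda_{n_k}]$ is nonzero on $\Theta_N$. On the other hand, any product with a factor $[\Lambda_m]$, $m\leq N$, vanishes on $\Theta_N$.

Repeat the construction with $N$ replaced by $n_k$, and so on. We get infinite sequences of tori and of cohomology classes whose pairing is triangular with nonzero diagonal. The tori are therefore linearly independent in $H_k(\cH;\mathbb Q)$. This proves part (2).

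An affine variety has the homotopy type of a finite complex, so the equivalences in Theorem \ref{main} follow from parts (1) and (2). \qed

\begin{rmk}
The same argument applies to a hyperbolic component in the moduli space of polynomials with $s\geq2$ escaping critical points. Take a generic map in it, with Green function $G$, and let $t$ be the largest value of $G$ at a finite critical value. In place of Lemma \ref{normal}, let $\Delta_0$ be the disk $\{G>t\}\cup\{\infty\}$, modified slightly so that it contains exactly one finite critical value and has none on its boundary. Its preimage is an annulus. The remaining deformations preserve the totally ramified fixed point. So the $k$-th Betti number is infinite for $1\leq k\leq s-1$. For the polynomial shift locus this range is $1\leq k\leq d-2$.
\end{rmk}

\begin{thebibliography}{McC}

\bibitem[BB]{BB} G. Bassanelli and F. Berteloot, \emph{Lyapunov exponents, bifurcation currents and laminations in bifurcation loci}, Math. Ann. 345 (2009).

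\bibitem[BDK]{BDK} P. Blanchard, R. Devaney and L. Keen, \emph{The dynamics of complex polynomials and automorphisms of the shift}, Invent. Math. 104 (1991).

\bibitem[BH]{BH} B. Branner and J. Hubbard, \emph{The iteration of cubic polynomials II: patterns and parapatterns}, Acta Math. 169 (1992).

\bibitem[Ca]{Ca} D. Calegari, \emph{Sausages and butcher paper}, arXiv:2105.11265.

\bibitem[CT]{CT} G. Cui and L. Tan, \emph{A characterization of hyperbolic rational maps}, Invent. Math. 183 (2011).

\bibitem[DH]{DH} A. Douady and J. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).

\bibitem[GK]{GK} L. Goldberg and L. Keen, \emph{The mapping class group of a generic quadratic rational map and automorphisms of the 2-shift}, Invent. Math. 101 (1990).

\bibitem[SGA]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

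\bibitem[L]{L} Y. Luo, \emph{On hyperbolic rational maps with finitely connected Fatou sets}, arXiv:2004.02797.

\bibitem[MSS]{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[McC]{McC} D. McCullough, \emph{Twist groups of compact 3-manifolds}, Topology 24 (1985).

\bibitem[Mc1]{Mc1} C. McMullen, \emph{Automorphisms of rational maps}, in Holomorphic Functions and Moduli I, Springer, 1988.

\bibitem[Mc2]{Mc2} C. McMullen, \emph{Complex Dynamics and Renormalization}, Ann. of Math. Studies 135, Princeton, 1994.

\bibitem[M1]{M1} J. Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. 2 (1993).

\bibitem[M2]{M2} J. Milnor, \emph{Hyperbolic components}, with an appendix by A. Poirier, Contemp. Math. 573 (2012).

\bibitem[M3]{M3} J. Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton, 2006.

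\bibitem[P]{P} F. Przytycki, \emph{Iterations of rational functions: which hyperbolic components contain polynomials?}, Fund. Math. 149 (1996).

\bibitem[QY]{QY} W. Qiu and F. Yang, \emph{Quasisymmetric uniformization and Hausdorff dimensions of Cantor circle Julia sets}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[R]{R} M. Rees, \emph{Components of degree two hyperbolic rational maps}, Invent. Math. 100 (1990).

\bibitem[S]{S} Z. S\l odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. 111 (1991).

\bibitem[WY]{WY} X. Wang and Y. Yin, \emph{Global topology of hyperbolic components I: Cantor circle case}, arXiv:1603.09309.

\bibitem[ZJ]{ZJ} G. Zhang and Y. Jiang, \emph{Combinatorial characterization of sub-hyperbolic rational maps}, Adv. Math. 221 (2009).

\end{thebibliography}

\end{document}
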